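\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\allowdisplaybreaks
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hb}{h_{\mathrm{b}}}

\begin{document}

\title{Semi-Deterministic Wiretap Broadcast Channels Without Stealth: The Secrecy-Capacity Region is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Goldfeld and Permuter gave a single-letter formula for the secrecy-capacity region of the semi-deterministic wiretap broadcast channel (SD-WTBC) under a stealth condition, which requires the eavesdropper's observation to be exponentially close to i.i.d. We determine whether this condition can be removed. The formula remains valid under weak secrecy and a sublinear stealth divergence. With no stealth at all, it still gives the maximum of $\lambda R_1+R_2$ for $\lambda\le1$, where $R_1$ is the rate of the deterministic receiver. For every $\lambda>1$ it fails on an explicit channel. Our main result is that no computable formula can take its place: no algorithm approximates, to within any fixed additive error, the ordinary secrecy-capacity region of a given memoryless SD-WTBC with finite alphabets and rational transition probabilities. The proof constructs channels whose good codes must contain approximate solutions to prescribed constraints on permutations. It then invokes the undecidability of subgroup tests, due to Bowen, Chapman, Lubotzky and Vidick.
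\end{abstract}

\section{Introduction}

The wiretap channel \cite{Wyner,CK} and the broadcast channel with one deterministic output \cite{GP80,Marton} were both solved by 1980. The semi-deterministic wiretap broadcast channel (SD-WTBC) combines them. A sender with input $X$ conveys one message to a receiver that observes a function $Y_1$ of $X$, and another to a receiver that observes a noisy output $Y_2$. Both messages are to be hidden from an eavesdropper that observes $Z$. Random coding achieves the closed convex hull $\cR$ of the nonnegative pairs that satisfy
\begin{equation}\label{eq:region}
\begin{aligned}
R_1&\le H(Y_1|Z),\\
R_2&\le I(U;Y_2)-I(U;Z),\\
R_1+R_2&\le H(Y_1|Z,U)+I(U;Y_2)-I(U;Z)
\end{aligned}
\end{equation}
for some Markov chain $U-X-(Y_1,Y_2,Z)$.

Two converses for $\cR$ are known. Benammar and Piantanida \cite{BP} proved one when $Y_2$ is less noisy than $Z$, and left the general case open. Goldfeld and Permuter \cite[Theorem 1]{GP} covered all channels, through an analogy with Gelfand-Pinsker channels. In exchange, they restricted the codes to those achieving \emph{stealth} \cite{HK}: the law of the eavesdropper's sequence must approach a product law, at an exponential or other sufficiently fast rate. They remarked that they knew no solved model in which stealth changes the secrecy-capacity. It is therefore natural to expect that $\cR$ is the secrecy-capacity region with neither hypothesis.

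\subsection{The Role of Stealth and its Implications}

We show that this expectation is false, and that the problem without stealth has no computable solution.

Part of the theorem of \cite{GP} does extend. Its converse holds under weak secrecy whenever the stealth divergence is $o(n)$, and for $\lambda\le1$ its bound on $\lambda R_1+R_2$ needs no stealth (Theorem~\ref{th:positive}). This range of weights is optimal. For each $\lambda>1$ we give a channel with $64$ inputs on which dropping stealth strictly increases the largest value of $\lambda R_1+R_2$ (Theorem~\ref{th:separation}).

Such an example leaves room for a better formula with more auxiliary random variables. Our main result, Theorem~\ref{th:main}, excludes this. The rational rate pairs outside the secrecy-capacity region cannot be enumerated by an algorithm that is given the channel. Hence there is no single-letter characterization with computable cardinality bounds, and no computable sequence of outer bounds converges to the region on every channel. It also follows that the rate lost by requiring stealth is unbounded.

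\subsection{Uncomputability in Information Theory}

Capacity is known to be uncomputable for channels with memory \cite{EPG,BSP}. For networks whose graph is part of the input, Li \cite{Li} and K\"uhne and Yashfe \cite{KY} proved that network coding is undecidable. Yashfe \cite{Yashfe} proved the undecidability of membership in the almost entropic cones, which are tied to network capacity by \cite{CG}. These results use either channel memory or an unbounded number of terminals. For memoryless channels with few terminals, multi-letter inputs have been shown to beat particular inner bounds, including that of Han and Kobayashi \cite{NXY} and, recently, that of Marton \cite{HLL}. We know of no earlier uncomputability result for the vanishing-error capacity region of a finite-alphabet memoryless model with a fixed number of terminals.

The undecidable problem that we use comes from the refutation of the Aldous-Lyons conjecture \cite{BCLV,BCV}, which builds on $\mathsf{MIP}^*=\mathsf{RE}$ \cite{MIP}. Several steps of our reduction adapt known ideas. The differential inequality \eqref{eq:chain} is a version of the Poisson clock argument for submodular functions \cite{CCPV}. Conditioning on a sparse random set of coordinates is the pinning technique of \cite{Montanari}. Lemma~\ref{lem:dict} follows Kalai's Fourier proof of Arrow's theorem \cite{Kalai} and the Friedgut-Kalai-Naor theorem \cite{FKN}.

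\subsection{Organization}

Section~\ref{sec:prelim} collects notation and tools, and Section~\ref{sec:setup} defines the SD-WTBC and subgroup tests. Section~\ref{sec:reduction} converts a test into a family of channels. The results are stated in Section~\ref{sec:results} and proved in Section~\ref{sec:proofs}. Section~\ref{sec:end} describes what remains open.

\section{Notations and Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, $\hb$ is the binary entropy function, and $[n]=\{1,\dots,n\}$. Boldface letters denote sequences, and $B_D$ is the restriction of a vector $B$ to an index set $D$. A \emph{sign} is a random variable with values in $\{\pm1\}$. Put $\iota(m)=1-\hb(\frac{1+m}2)$, so that $1-H(S|V)=\E\,\iota(\E[S|V])$ for a sign $S$. The power series of $\iota$ gives
\begin{equation}\label{eq:iota}
m^2/2\le\iota(m)\le m^2,
\end{equation}
with equality on the right only for $m\in\{0,\pm1\}$.

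We use three standard facts. First, for a sign $S$, the entropy $H(S|V)$ is uniformly continuous in the law of $(S,V)$ under total variation, independently of the alphabet of $V$ \cite{AF}. Second, if an independent random set $D$ contains each index with probability $\alpha$, then $H(B_D|V,D)\ge\alpha H(B|V)$ (Shearer's inequality). Third, with $Q_t=(F_1,\dots,F_{t-1},G_{t+1},\dots,G_n)$, telescoping gives
\begin{equation}\label{eq:tele}
H(\mathbf F|V)-H(\mathbf G|V)=\sum_{t=1}^n\big[H(F_t|V,Q_t)-H(G_t|V,Q_t)\big].
\end{equation}

\begin{lemma}[Nearly Additive Boolean Functions]\label{lem:dict}
Fix $K\ge3$ and $\epsilon>0$. There is $\delta>0$ with the following property. Let $\mathcal J$ be any finite set, and place its elements independently and uniformly in blocks $D_1,\dots,D_K$. If $\Phi:2^{\mathcal J}\to[-1,1]$ satisfies
\[
\E\Big(1-\sum_{a=1}^K\Phi(D_a)\Big)^2\le\delta
\qquad\text{and}\qquad
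\E\,\mathrm{dist}\big(\Phi(D_1),\{0,1\}\big)^2\le\delta,
\]
then $\E|\Phi(D_1)-\one{i\in D_1}|\le\epsilon$ for some $i\in\mathcal J$.
\end{lemma}

All lemmas are proved in Section~\ref{sec:proofs}.

\section{Problem Setup}\label{sec:setup}

\subsection{Semi-Deterministic Wiretap Broadcast Channels}

An SD-WTBC is a memoryless channel $p=p_{Y_1,Y_2,Z|X}$ on finite alphabets in which $Y_1$ is a function of $X$. It is \emph{rational} if its transition probabilities are. An $(n,R_1,R_2)$-code has independent uniform messages $M_1,M_2$ of rates $R_1,R_2$, a stochastic encoder that produces $\mathbf X$, and decoders that estimate $M_1$ from $\mathbf Y_1$ and $M_2$ from $\mathbf Y_2$.

\begin{definition}[Secrecy-Capacity Regions]
A rate pair is \emph{achievable} if some sequence of $(n,R_1,R_2)$-codes has vanishing error probability and $I(M_1,M_2;\mathbf Z)=o(n)$. The closure of the set of achievable pairs is $\cC(p)$. The pair is achievable \emph{with weak stealth} if, in addition, $\mathsf D(P_{\mathbf Z}\|q_Z^n)=o(n)$ for some law $q_Z$. The closed convex hull of these pairs is $\cC_{\mathsf{st}}(p)$.
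\end{definition}

The convex hull follows the convention of \cite{GP}. The region $\cC(p)$ is convex by time sharing, and the $k$-fold product channel satisfies $\cC(p^k)=k\,\cC(p)$.

For a law $p_{U,\mathbf X}$ on $n$ channel uses, write
\[
\sa_n=H(\mathbf Y_1|\mathbf Z),\qquad
\sbb_n(U)=I(U;\mathbf Y_2)-I(U;\mathbf Z),\qquad
\scc_n(U)=H(\mathbf Y_1|\mathbf Z,U).
\]
We omit the subscript when $n=1$. The bounds defining $\cR(p)$ in \eqref{eq:region} are $\sa$, $\sbb$ and $\sbb+\scc$, and it suffices to take $|\mathcal U|\le|\mathcal X|+1$.

\begin{proposition}[Direct Part of {\cite[Theorem 1]{GP}}, Based on \cite{YAG}]\label{prop:direct}
The region $\cR(p)$ lies in the closed convex hull of the pairs achievable with $I(M_1,M_2;\mathbf Z)\to0$ and $\mathsf D(P_{\mathbf Z}\|q_Z^n)\to0$ for some $q_Z$.
\end{proposition}

In particular, $\frac1n\cR(p^n)\subseteq\cC(p)$ for all $n$. In the other direction, take codes that achieve $(R_1,R_2)$ and put $U=M_2$. Secrecy gives $nR_1\le H(M_1|M_2,\mathbf Z)+o(n)$, and Fano's inequality then gives
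\begin{equation}\label{eq:fano}
nR_1\le\scc_n(U)+o(n)\le\sa_n+o(n),\qquad nR_2\le\sbb_n(U)+o(n).
\end{equation}

\subsection{Subgroup Tests}

\begin{definition}[Subgroup Test]
A \emph{test} consists of a finite set $\Sigma$, a finite nonempty set $\Lambda$ of words in the free group on $\Sigma$, and a family of \emph{forbidden} subsets of $\Lambda$. A \emph{finite action} assigns to each letter of $\Sigma$ a permutation of a finite nonempty set $\Omega$. A point $x\in\Omega$ \emph{fails} if $\{w\in\Lambda:wx=x\}$ is forbidden. The test is \emph{satisfiable} if there are finite actions in which the fraction of failing points is arbitrarily small.
\end{definition}

In \cite{BCLV}, a test is a probability distribution on finitely many such constraints. Merging those of positive probability gives the form above, and satisfiability is the statement that the sofic value equals $1$. The main theorem of \cite{BCV}, combined with the reduction from games to tests in \cite{BCLV}, gives the following.

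\begin{proposition}[Undecidability of Tests \cite{BCLV,BCV}]\label{prop:bclv}
There is an algorithm that converts a Turing machine into a test that is satisfiable if and only if the machine halts.
\end{proposition}

\section{From Subgroup Tests to Channels}\label{sec:reduction}

\subsection{Masked Channels}

All our channels have the following form. Let $W$ range over a finite set, and let $S\in\{\pm1\}^m$, with the coordinates of $S$ divided into groups called \emph{sites}. Let $B$ be a function of $(W,S)$. Fix a channel from $(W,S)$ to a pair $(A,C)$ with $C\in\mathbb Z_q$. The associated \emph{masked channel} is the SD-WTBC
\[
X=(W,S,S',Y_1),\qquad Y_2=(B,G),\qquad Z=(A,\,C+Y_1),
\]
where $S'\in\{\pm1\}^m$ and $Y_1\in\mathbb Z_q$. For each site, $G$ contains an independent fair coin. Depending on the coin, it also contains the restriction to that site of either $S'$ or the coordinatewise product $SS'$.

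\begin{lemma}[Rates of a Masked Channel]\label{lem:mask}
\begin{enumerate}
\item For any law of $(\mathbf W,\mathbf S)$ on $n$ uses, the pair
\[
\tfrac1n\big(H(\mathbf C|\mathbf A),\ nm+H(\mathbf B)-I(\mathbf W,\mathbf S;\mathbf A,\mathbf C)\big)
\]
belongs to $\frac1n\cR(p^n)$, provided its second coordinate is nonnegative.
\item For any $p_{U,\mathbf X}$ we have $\sa_n\le H(\mathbf C|\mathbf A)$ and $\scc_n(U)\le H(\mathbf C|\mathbf A,U)$.
\item Let $O$ be obtained by passing the sites of $S$ through independent channels, each of which erases its input with a fixed probability of at least $1/2$. For any $p_{U,\mathbf X}$,
\[
I(U;\mathbf Y_2)-I(U;\mathbf O)\le nm+H(\mathbf B)-I(\mathbf S;\mathbf O).
\]
\end{enumerate}
\end{lemma}

\subsection{Templates and Wirings}

\begin{definition}[Template]
A \emph{template} consists of a finite set $\cK$ of \emph{port types}, a partition of $\cK$ into \emph{site types}, a second partition into \emph{wire types} of size $2$ or $3$, and a nonempty list of \emph{check types}. Each check type is a nonempty subset of a site type.
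\end{definition}

Over a finite set $\Omega$, the \emph{ports} are the elements of $\cK\times\Omega$. The \emph{sites} and \emph{checks} are the sets $F\times\{x\}$, where $x\in\Omega$ and $F$ is a site type or a check type, respectively. A \emph{wire} consists of one port of each type in some wire type, and these ports must lie in distinct sites.

\begin{definition}[Wiring]
A \emph{wiring} is a family of disjoint wires. A check is \emph{exposed} if each of its ports can be assigned another port of the same wire, in such a way that the assigned ports lie in distinct sites. The \emph{defect} of a wiring is the total number of uncovered ports and exposed checks, divided by $|\Omega|$.
\end{definition}

\begin{lemma}[From Tests to Templates]\label{lem:template}
From a test one can compute a template with the following properties. If the test is satisfiable, there are wirings of arbitrarily small defect that cover all ports. If there are wirings of arbitrarily small defect, the test is satisfiable.
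\end{lemma}

\subsection{The Channels of a Template}

Fix a template with $\kappa=|\cK|$ port types and $d$ wire types. Choose dyadic rationals $\theta_k>1/4$, $k\in\cK$, such that
\begin{equation}\label{eq:weights}
\text{a multiset of port types has total weight $1$ if and only if it is a wire type.}
\end{equation}
Such weights can be found by search. Indeed, only multisets of size at most $3$ matter. In the affine space where every wire type has weight $1$, each other multiset rules out at most a proper affine subspace.

Let $q$ be a power of $2$ with all $q\theta_k$ integral. For each wire type, partition $\mathbb Z_q$ into sets $\mathcal I_k$ of size $q\theta_k$, one for each of its port types $k$. Choose $0<\tau_0\le1/(2\kappa)$ with $e^{-\tau_0/q}$ rational.

For $L\ge L_0=4\kappa+\log(2q)$, let $p_L$ be the masked channel with the following data.
\begin{enumerate}
\item \underline{Input:} The vector $S$ has one sign for each port over $[L]$, and the sites are those of the template. Also $W\in\mathbb Z_q^{\cK}$. A port $j$ of type $k$ has weight $\theta_j=\theta_k$ and \emph{label} $W_j=W_k$.
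\item \underline{Selection:} A port $j$ of type $k$ is \emph{selected} if $W_j\in\mathcal I_k$. We put $B_j=S_j$ if $j$ is selected, and $B_j=0$ otherwise.
\item \underline{Leakage:} Independently, each site reveals at most one of its ports, and port $j$ is revealed with probability $1-e^{-\theta_j\tau_0}$. A site that reveals nothing is \emph{silent}; this has probability at least $1/2$. Let $E$ list the revealed ports and their signs.
\item \underline{Audit:} We put $A=(E,\Gamma)$, where $\Gamma$ and $C$ depend on an independent choice among three cases.
\begin{itemize}
\item With probability $1/L$, a uniform port $j$ is drawn, $\Gamma=(j,S_j)$ and $C=W_j$.
\item With probability $1/L$, a uniform check $F$ is drawn and $\Gamma=F$. If the site of $F$ is silent, $C\in\{0,1\}$ encodes $\Pi_F=\prod_{j\in F}S_j$. If not, $C$ is a fresh fair bit.
\item Otherwise there is no audit, $\Gamma$ is empty and $C=0$.
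\end{itemize}
\end{enumerate}
The channel $p_L$ is rational, and so is the pair
\begin{equation}\label{eq:target}
R_1^{(L)}=\frac1L\Big(1-\frac{4\kappa}L\Big)\log(2q),\qquad
R_2^{(L)}=L\big(\kappa+de^{-\tau_0}\big)-\log(2q).
\end{equation}

\begin{proposition}[From Tests to SD-WTBCs]\label{prop:reduction}
A test is satisfiable if and only if the channels of its template satisfy $(R_1^{(L)},R_2^{(L)})\in\cC(p_L)$ for every $L\ge L_0$.
\end{proposition}

The idea is as follows. The first rate forces the audited labels and products to be unpredictable to the eavesdropper. The second forces the selected signs to have much more entropy than the revealed signs. With unpredictable labels, this is possible only if the signs are essentially repeated along the wires of a wiring. An exposed check would then make its product predictable. The labels are shared by $L$ ports so that their own entropy is negligible.

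\section{Secrecy-Capacity Results}\label{sec:results}

For a region $\mathcal A$, let $s_\lambda(\mathcal A)=\max\{\lambda R_1+R_2:(R_1,R_2)\in\mathcal A\}$.

\begin{theorem}[Where the Formula Holds]\label{th:positive}
Every SD-WTBC satisfies $\cC_{\mathsf{st}}(p)=\cR(p)$, and $s_\lambda(\cC(p))=s_\lambda(\cR(p))$ for $0\le\lambda\le1$.
\end{theorem}

\begin{theorem}[Where the Formula Fails]\label{th:separation}
For every $\lambda>1$ there is an SD-WTBC with $64$ inputs for which $s_\lambda(\cC(p))>s_\lambda(\cR(p))$.
\end{theorem}

\begin{theorem}[Uncomputability of the Secrecy-Capacity Region]\label{th:main}
Let $p$ range over the rational SD-WTBCs.
\begin{enumerate}
\item The set of triples $(p,R_1,R_2)$ with rational $(R_1,R_2)\notin\cC(p)$ is not recursively enumerable.
\item For no constant $c$ is there an algorithm that, given $p$, outputs a rational polygon within Hausdorff distance $c$ of $\cC(p)$.
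\item For every computable choice of $k=k(p)$, the Hausdorff distance between $\cC(p)$ and $\frac1k\cR(p^k)$ is unbounded. In particular, so is the distance between $\cC(p)$ and $\cC_{\mathsf{st}}(p)$.
\end{enumerate}
\end{theorem}

\begin{remark}[Single-Letter Formulas]
Consider a formula that takes a union, over joint laws on alphabets of computably bounded size, of regions cut out by finitely many non-strict rational linear inequalities in the rates and the joint entropies. By compactness, a sufficiently fine grid search certifies any rational point outside such a union, or outside its convex hull. By Theorem~\ref{th:main}, no such formula describes $\cC(p)$ for all $p$. There is no conflict with the first-order characterizations of \cite{LiFO}, which have no cardinality bounds.
\end{remark}

\begin{remark}[Secrecy Metric]
Our direct proofs use only Proposition~\ref{prop:direct}, and our converses use only weak secrecy. All three theorems therefore hold under strong secrecy as well.
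\end{remark}

\begin{remark}[Comparison to Past Results]
Theorem~\ref{th:positive} weakens the reliability, secrecy and stealth hypotheses of the converse in \cite[Theorem 1]{GP}. Its proof uses standard techniques, and the part for $\lambda\le1$ is close to the outer bound of \cite[Corollary 1]{BP}. Theorems~\ref{th:separation} and~\ref{th:main} show that the less-noisy hypothesis of \cite{BP} and the stealth hypothesis of \cite{GP} cannot both be dropped. Only Theorem~\ref{th:main} depends on Proposition~\ref{prop:bclv}.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:dict}}

Let $\delta\to0$ along any sequence of instances. Put $\alpha=1/K$, and expand $\Phi$ in the orthonormal basis of products of $\chi_i(D)=(\one{i\in D}-\alpha)/\sqrt{\alpha(1-\alpha)}$. Since $\E\chi_i(D_1)\chi_i(D_2)=-1/(K-1)$,
\[
\E\Big(1-\sum_a\Phi(D_a)\Big)^2=\big(1-K\hat\Phi(\emptyset)\big)^2
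+K\sum_{J\ne\emptyset}\hat\Phi(J)^2\Big[1+(K-1)\Big(\frac{-1}{K-1}\Big)^{|J|}\Big].
\]
The bracket vanishes for $|J|=1$ and is at least $3/4$ for $|J|\ge2$. So $\Phi$ is within $o(1)$ in $L^2$ of its affine part $\Psi=a_0+\sum_ia_i\chi_i$, and $a_0\to\alpha$.

Let $f$ be the rounding of $\Phi$ to $\{0,1\}$. Then $\|\Psi-f\|_2\to0$, and hence $\sum_ia_i^2\to\alpha(1-\alpha)$. By Hoeffding's inequality, $\|\Psi\|_8$ is bounded in terms of $K$. H\"older's inequality therefore shows that $\Psi^2-\Psi=(\Psi-f)(\Psi+f-1)$ tends to $0$ in $L^2$. Its coefficient at $\chi_i\chi_k$ is $2a_ia_k$, so $\sum_{i<k}a_i^2a_k^2\to0$. Thus one index $i$ carries all but $o(1)$ of $\sum_ka_k^2$, and $\Phi$ is within $o(1)$ of $\alpha\pm(\one{i\in D}-\alpha)$. The minus sign is impossible, since it gives the value $2\alpha-1\le-1/3$ with probability $\alpha$.

\subsection{Proof of Lemma~\ref{lem:mask}}

For (1), take $\mathbf S'$ and $\mathbf Y_1$ uniform and independent of each other and of $(\mathbf W,\mathbf S)$. Put $U=(\mathbf W,\mathbf S,\mathbf S')$. Then $\sa_n=H(\mathbf C|\mathbf A)$, $I(U;\mathbf Y_2)=nm+H(\mathbf B)$, and $I(U;\mathbf Y_1,\mathbf Z)=I(\mathbf W,\mathbf S;\mathbf A,\mathbf C)$. The stated pair is the corner $\frac1n(\sa_n,\sbb_n+\scc_n-\sa_n)$.

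For (2), note that $\mathbf Y_1$ and $\mathbf C$ determine each other given $\mathbf Z$, and that $\mathbf Z$ contains $\mathbf A$.

For (3), any input law at a single site $s$ satisfies
\[
I(S_s,S_s';G_s)=\tfrac12H(S_s')+\tfrac12H(S_sS_s')\ge\tfrac12H(S_s)\ge I(S_s;O_s).
\]
As in \cite{KM}, applying \eqref{eq:tele} across the sites of all channel uses gives $I(\mathbf X;\mathbf G|U)\ge I(\mathbf X;\mathbf O|U)$. Hence $I(U;\mathbf Y_2)-I(U;\mathbf O)\le I(\mathbf X;\mathbf Y_2)-I(\mathbf X;\mathbf O)$. Finally, $I(\mathbf X;\mathbf Y_2)\le nm+H(\mathbf B)$.

\subsection{Proof of Lemma~\ref{lem:template}}

An \emph{edge} $e$ from a site type $a$ to a site type $a'$ is a new wire type with one port type in each. In a wiring that covers all ports, $e$ defines a permutation $\pi_e$ of $\Omega$. If $a\ne a'$, any permutation can occur. If $a=a'$, exactly the permutations without fixed points can occur.

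\emph{Letters.} Start with a site type $o$. Take the letters of $\Sigma$, and two more letters $g_w,g_w'$ for each $w\in\Lambda$. For each such letter $g$, add a new site type and two edges $e_g,e_g'$ from $o$ to it. Let $g$ act by $\pi_{e_g}^{-1}\pi_{e_g'}$. For each $w\in\Lambda$, also add an edge from $o$ to itself, and call its permutation $f_w$.

\emph{Relations.} We enforce $g_w=w$ and $g_w'=f_w^{-1}w$. Each relation says that a closed walk through site types $a_0,\dots,a_r=a_0$ acts as the identity, where an edge traversed backward acts by its inverse. For each relation, add a site type $z$ and edges $c_l$ from $z$ to $a_l$, with $c_r=c_0$. For the step $e$ from $a_{l-1}$ to $a_l$, add a wire type with three new port types, in $z$, $a_{l-1}$ and $a_l$. Add two check types as well. The first consists of the new port type in $a_{l-1}$, the initial port type of the step $e$, and the final port type of $c_{l-1}$. The second consists of the new port type in $a_l$ and the final port types of $e$ and $c_l$.

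Suppose that a wire of the new type has its ports at $x,y,y'\in\Omega$, in this order. Since $z$ differs from $a_{l-1}$ and $a_l$, the first check at $y$ is unexposed exactly when $\pi_{c_{l-1}}x=y$ and $\pi_ey=y'$. The second check at $y'$ is unexposed exactly when $\pi_{c_l}x=y'$ and $\pi_ey=y'$. If all these checks are unexposed, then $\pi_{c_l}=\pi_e\pi_{c_{l-1}}$ at every step, so the relation holds. Conversely, if the relation holds, these equations with $\pi_{c_0}=\mathrm{id}$ define wires that leave the checks unexposed.

\emph{Forbidden sets.} For each forbidden $P\subseteq\Lambda$, add the check type formed by the initial port types of $e_g$ and $e_g'$, for all
\[
g\in\{g_w':w\in P\}\cup\{g_w:w\notin P\}.
\]
It is unexposed at $x$ exactly when one of these letters fixes $x$.

Given a finite action, take two disjoint copies of it. Let $f_w$ agree with $w$ on the points that $w$ moves, and exchange the two copies of each point that $w$ fixes. Then $g_w'=f_w^{-1}w$ fixes exactly the points that $w$ moves. The resulting wiring covers all ports and has one exposed check for each failing point.

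Conversely, take a wiring of defect $\epsilon$, and extend the partial injection defined by each edge to a permutation. Each deduction above uses boundedly many wires and checks, reached from $x$ by injective maps. So at all but $O(\epsilon)|\Omega|$ points $x$, the relations hold, no $f_w$ fixes $x$, and each forbidden $P$ has a listed letter that fixes $x$. If this letter is $g_w$, then $wx=x$ with $w\notin P$. If it is $g_w'$, then $wx=f_wx\ne x$ with $w\in P$. Hence $x$ does not fail.

\subsection{Proof of Proposition~\ref{prop:reduction}}

\subsubsection{\underline{Direct}}

Take a wiring over $[n]$ that covers all ports and has defect $\epsilon$. Give each of its $dn$ wires a uniform label in $\mathbb Z_q$ and $L$ uniform signs, all independent. In channel use $x$, let $W_k$ be the label of the wire through $(k,x)$, and let $S_{(k,\ell)}$ be the $\ell$th sign of that wire. The input thus consists of $L$ copies of the wiring with common labels.

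Exactly one port of each wire is selected, so $H(\mathbf B)\ge dnL$. The ports of a wire lie in distinct sites and their weights sum to $1$, so each copy of a wire is entirely unrevealed with probability $e^{-\tau_0}$. Therefore
\[
I(\mathbf W,\mathbf S;\mathbf A,\mathbf C)\le dnL(1-e^{-\tau_0})+n\log(2q).
\]
The second coordinate in Lemma~\ref{lem:mask}(1) is thus at least $R_2^{(L)}$.

A use $x$ shares wires with at most $2\kappa$ other uses. With probability at least $1-4\kappa/L$, none of these is audited. On this event, condition on $\mathbf A$ and on all $C_{x'}$ with $x'\ne x$. An audited label in use $x$ is then uniform on $\mathbb Z_q$. If an unexposed check is audited, $C_x$ is a fair bit. This is clear if its site is not silent. If the site is silent, some wire through the check is entirely unrevealed, because revealed ports lie in distinct sites. The sign of that wire occurs exactly once in the product. Summing over $x$ gives
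\[
H(\mathbf C|\mathbf A)\ge\sum_xH\big(C_x\big|\mathbf A,(C_{x'})_{x'\ne x}\big)\ge n\big(R_1^{(L)}-\epsilon\big).
\]
Let $\epsilon\to0$. Since $\cC(p_L)$ is closed, it contains the pair \eqref{eq:target}.

\subsubsection{\underline{Converse}}

Suppose that \eqref{eq:target} lies in $\cC(p_L)$ for every $L\ge L_0$. By \eqref{eq:fano}, for each $L$ there are $n$ and $p_{U,\mathbf X}$ with
\[
\sa_n\ge n\big(R_1^{(L)}-L^{-2}\big),\qquad\sbb_n(U)\ge n\big(R_2^{(L)}-1\big).
\]
We regard the $n$ uses as one system of ports over $\Omega=[n]\times[L]$, put $N=nL$, and drop the boldface. Thus $\sum_j\theta_j=dN$. Our goal is a wiring over $\Omega$ of defect $o(1)$. From now on, $o(\cdot)$ refers to $L\to\infty$ with the template and any auxiliary parameters fixed. Constants in $O(\cdot)$ depend only on the template.

Let $\cB$ be the set of selected ports. Since $H(W)\le n\kappa\log q=o(N)$, Lemma~\ref{lem:mask}(3) with $O=E$ gives
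\begin{equation}\label{eq:gain}
H(B|W)-I(S;E)\ge dNe^{-\tau_0}-o(N).
\end{equation}

\medskip\noindent\textbf{Step 1: The audits.}
Give each site an independent clock that reveals at most one port during $[0,\tau_0]$, so that $j$ is revealed by time $\tau$ with probability $r_j=r_j(\tau)=1-e^{-\theta_j\tau}$. Let $T_\tau$ be the set revealed by time $\tau$, and put $E_\tau=(T_\tau,S_{T_\tau})$, so that $E=E_{\tau_0}$. Write $E_\tau^j$ for $E_\tau$ with the site of $j$ omitted, and define $E_\tau^F$ similarly for a check $F$.

Whenever we condition on a further random variable $V$, the clocks are drawn independently of $(W,S,V)$. We call $V$ \emph{light} if it determines $W$ and $H(V)=o(N)$.

By Lemma~\ref{lem:mask}(2), $H(C|A)\ge\frac nL(\log q+1-o(1))$. By subadditivity, $H(C|A)$ is at most $n/L$ times the sum of two averages. One is the average of $H(W_j|S_j,E)\le\log q$ over ports. The other is the average over checks of the entropy of the audit bit given $E$, and each term in it is at most $1-\frac12(1-H(\Pi_F|E^F_{\tau_0}))$. Both averages must be within $o(1)$ of their maxima. For the second, \eqref{eq:iota} and data processing give
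\begin{equation}\label{eq:parity}
\sum_F\E\big|\E[\Pi_F|E_\tau^F]\big|=o(N),\qquad 0\le\tau\le\tau_0.
\end{equation}
For the first, Pinsker's inequality shows that, on average over $j$, the label $W_j$ is within $o(1)$ in total variation of being uniform and independent of $(S_j,E)$. Hence $\E|\cB|=dN+o(N)$. Moreover, if $V$ determines $W$ and $E'$ is $E_\tau$ or $E_\tau^j$, uniform continuity gives
\begin{equation}\label{eq:label}
H(B_j|E',V)\le\PP(j\in\cB)\,H(S_j|E',j\in\cB)\le\theta_jH(S_j|E')+\epsilon_j,
\end{equation}
where $\sum_j\epsilon_j=o(N)$ uniformly in $\tau$.

\medskip\noindent\textbf{Step 2: The entropy profile.}
Let $h_V(\tau)=H(S_{T_\tau}|T_\tau,V)$, and write $h(\tau)=I(S;E_\tau)$ when $V$ is absent. Differentiating site by site gives
\begin{equation}\label{eq:deriv}
h_V'(\tau)=\sum_j\theta_j(1-r_j)H(S_j|E_\tau^j,V)\ge\sum_j\theta_jH(S_j|E_\tau,V).
\end{equation}
Each term of the first sum is nonincreasing in $\tau$, so $h_V$ is concave. Also $h-I(S;V)\le h_V\le h$. Put
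\[
\phi(\tau)=H(B|W)-h(\tau),\qquad u_V(\tau)=\sum_jH(B_j|E_\tau,V),\qquad g(\tau)=\sum_j\theta_jH(S_j|E_\tau).
\]
By \eqref{eq:label} and \eqref{eq:deriv}, uniformly in $\tau$,
\begin{equation}\label{eq:chain}
\phi\le H(B|E_\tau,W)\le u_W\le g+o(N)\le h'+o(N)=-\phi'+o(N).
\end{equation}
Thus $(e^\tau\phi)'\le o(N)$. We have $\phi(0)\le\E|\cB|=dN+o(N)$, while $e^{\tau_0}\phi(\tau_0)\ge dN-o(N)$ by \eqref{eq:gain}. It follows that $\phi=dNe^{-\tau}+o(N)$ on $[0,\tau_0]$, that is,
\begin{equation}\label{eq:profile}
H(B|W)=dN+o(N),\qquad h(\tau)=dN(1-e^{-\tau})+o(N).
\end{equation}
When concave functions converge to a differentiable limit, their derivatives converge at interior points. For light $V$ we also have $\phi-H(V)\le u_V\le u_W$. So for each fixed $\tau\in(0,\tau_0)$ and each light $V$,
\begin{equation}\label{eq:equal}
\text{$h'(\tau)$, $h_V'(\tau)$, $g(\tau)$ and $u_V(\tau)$ all equal $dNe^{-\tau}+o(N)$.}
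\end{equation}

We record two consequences. Write $\langle\zeta_j\rangle=\frac1{dN}\sum_j\theta_j\E\zeta_j$, and write $\zeta_j\approx\zeta_j'$ if $\langle|\zeta_j-\zeta_j'|\rangle=o(1)$. First, for every $V$,
\[
\tau\sum_j\theta_jH(S_j|V)\ge h_V(\tau)\ge h(\tau)-I(S;V).
\]
By \eqref{eq:iota}, \eqref{eq:profile} and the Cauchy-Schwarz inequality, any functions $\hat S_j\in[-1,1]$ of $V$ therefore satisfy
\begin{equation}\label{eq:pure}
\langle S_j\hat S_j\rangle^2\le\tau+\frac{2I(S;V)}{\tau dN}+o(1)
\end{equation}
for each fixed $\tau\in(0,\tau_0)$, uniformly in $V$. In words, a variable with a small information rate predicts few signs.

Second, let $D$ contain each port independently with probability $\alpha$, and put $V=(W,D,B_D)$. Shearer's inequality and subadditivity give $I(B_D;E_\tau|W,D)\ge\alpha(H(B|W)-u_W(\tau))$. Hence
\[
h_V(\tau)=h_W(\tau)-I(B_D;E_\tau|W,D)\le(1-\alpha)dN\tau+o(N).
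\]
By \eqref{eq:deriv} and concavity, $\sum_j\theta_jH(S_j|E_\tau,V)\le h_V(\tau)/\tau$. Let $\tau_L\to0$ slowly enough that the error term, which is uniform in $\alpha$, is $o(\tau_LN)$. Then $V_0=(W,E_{\tau_L})$ is light, and
\begin{equation}\label{eq:linear}
\big\langle H(S_j|V_0,D,B_D)\big\rangle\le1-\alpha+o(1).
\end{equation}
By our convention, the clocks used below are independent of those that produced $V_0$.

\medskip\noindent\textbf{Step 3: Almost every sign is a copy of a selected sign.}
We show that some light $V$ determines ports $i(j)\in\cB\cup\{j\}$ and signs $\sigma_j$ such that
\begin{equation}\label{eq:copy}
\sum_j\PP\big(S_j\ne\sigma_jS_{i(j)}\big)=o(N),\qquad\E\big|\{i(j):j\text{ a port}\}\big|\le dN+o(N).
\end{equation}
Fix $K\ge3$ and put $\alpha=1/K$. Let $D=D_1,\dots,D_K$ be an independent random partition of the ports, as in Lemma~\ref{lem:dict}. For a set $J$ of ports put $m_j(J)=\E[S_j|V_0,B_J]$. By \eqref{eq:profile},
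\[
\xi:=\E|\cB|-H(B|V_0)=o(N).
\]
Since $H(B_J|V_0)\le\E|\cB\cap J|$ for every fixed $J$, each of these inequalities has slack at most $\xi$.

\emph{(a) Different blocks give uncorrelated predictions.} Fix the partition and put $V_a=(V_0,B_{D_a})$. Then $I(V_1;V_2)\le H(V_0)+\xi=o(N)$. Draw $\tilde S$ from the law of $S$ given $V_1$, conditionally independently of $V_2$. It has the same law as $S$, and $I(\tilde S;V_2)\le I(V_1;V_2)$. Applying \eqref{eq:pure} to $(\tilde S,V_2)$ gives, uniformly in the partition,
\[
\langle m_j(D_1)m_j(D_2)\rangle=\langle\tilde S_jm_j(D_2)\rangle=o(1).
\]

\emph{(b) One port decides whether $S_j$ is known.} By (a),
\[
0\le\Big\langle\Big(S_j-\sum_am_j(D_a)\Big)^2\Big\rangle=1-K\langle m_j(D)^2\rangle+o(1).
\]
On the other hand, \eqref{eq:linear} says that $\langle\iota(m_j(D))\rangle\ge1/K-o(1)$. By \eqref{eq:iota} and its equality case, $S_j\approx\sum_am_j(D_a)$ and $\mathrm{dist}(m_j(D),\{0,\pm1\})\approx0$. A posterior mean of modulus close to $1$ rarely has the wrong sign, so $\mathrm{dist}(S_jm_j(D),\{0,1\})\approx0$.

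For each $j$ and each value of $(S,V_0)$, consider the function $J\mapsto S_jm_j(J)$. By Markov's inequality, it satisfies the hypotheses of Lemma~\ref{lem:dict} with $\delta=o(1)$, except with average probability $o(1)$. We obtain ports $i_j^*$, depending on $(S,V_0)$ but not on $D$, with
\begin{equation}\label{eq:dict}
m_j(D)\approx S_j\one{i_j^*\in D}.
\end{equation}
As $m_j(D)$ depends on $D$ only through $D\cap\cB$, we have $\one{i_j^*\in\cB}\approx1$.

\emph{(c) The deciding port is rarely biased.} For fixed $D$, subadditivity gives
\[
\E\sum_{i\in\cB\setminus D}\iota(m_i(D))\le\E|\cB\setminus D|-H(B|V_0,B_D)\le\xi.
\]
So the numbers $v_i=\E_D[\one{i\in\cB\setminus D}|m_i(D)|]$, which depend on $(S,V_0)$, satisfy $\E\sum_iv_i=o(N)$. Let $\cO$ be the set where $v_i$ exceeds a threshold that tends to $0$ slowly enough that $\E|\cO|=o(N)$. Then $H(\cO)=o(N)$ as well.

Let $\bar m_j$ be the average of $m_j(D)$ over an independent resampling of $D$ inside $\cO$. This is a function of $V'=(V_0,D,\cO,S_{D\cup\cO})$, and $H(V')\le\kappa N(\hb(\alpha)+\alpha)+o(N)$. The resampled set has the law of $D$ given $(S,V_0)$, so \eqref{eq:dict} gives
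\[
\bar m_j\approx S_j\big(\one{i_j^*\in D\setminus\cO}+\alpha\one{i_j^*\in\cO}\big).
\]
Truncating $\bar m_j/\alpha$ to $[-1,1]$ yields a function $\hat S_j$ of $V'$ with $\hat S_j\approx S_j\one{i_j^*\in D\cup\cO}$. By \eqref{eq:pure},
\begin{equation}\label{eq:few}
\big\langle\one{i_j^*\in D\cup\cO}\big\rangle\le\delta_K+o(1),\qquad\text{where $\delta_K\to0$ as $K\to\infty$.}
\end{equation}

\emph{(d) Identifying the copy.} Put $V=(V_0,D,B_D)$. For $i\in\cB\setminus D$, Bayes' rule reads
\[
\big(1+S_im_i(D)\big)\,m_j(D\cup\{i\})=m_j(D)+S_i\,\E[S_iS_j|V].
\]
Evaluate this identity at $i=i_j^*$, on the event $i_j^*\in\cB\setminus(D\cup\cO)$. There $m_i(D)\approx0$ by the definition of $\cO$, and $m_j(D)\approx0$ by \eqref{eq:dict}. Also $m_j(D\cup\{i\})\approx S_j$ by \eqref{eq:dict}, because the law of $D\cup\{i\}$ is at most $K$ times that of $D$. Hence $\max_{i\in\cB}|\E[S_iS_j|V]|\approx1$ on this event.

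Let $i(j)$ attain this maximum, and let $\sigma_j$ be the sign of the corresponding correlation. If $\cB$ is empty, which has probability $o(1)$ by (b), put $i(j)=j$ and $\sigma_j=1$. These are functions of $V$. By \eqref{eq:few}, the average error probability is at most $\delta_K+o(1)$. Moreover $H(V)\le\kappa N(\hb(\alpha)+\alpha)+o(N)$. Letting $K$ grow sufficiently slowly with $L$ proves \eqref{eq:copy}.

We keep this $V$ for the rest of the proof. The fibers of $j\mapsto i(j)$ are called \emph{classes}.

\medskip\noindent\textbf{Step 4: The eavesdropper does not need $V$.}
Fix $\tau\in(0,\tau_0)$ and put $\mu_j=\E[S_j|E_\tau^j]$. By \eqref{eq:deriv} and \eqref{eq:equal}, $\sum_jI(S_j;V|E_\tau^j)=o(N)$. Pinsker's inequality gives $\mu_j\approx\E[S_j|E_\tau^j,V]$.

Suppose that $V$ assigns to some ports $j$ a sign $\sigma_j'$ and a port $j^\circ$ in another site, and that the expected number of these $j$ with $S_j\ne\sigma_j'S_{j^\circ}$ is $o(N)$. When $j^\circ$ is revealed, the estimate $\sigma_j'S_{j^\circ}$ is a function of $(E_\tau^j,V)$. Summing over the ports that received an assignment, we conclude that
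\begin{equation}\label{eq:transfer}
\E\sum_j\one{j^\circ\in T_\tau}|S_j-\mu_j|=o(N).
\end{equation}
We also note that \eqref{eq:deriv} and \eqref{eq:equal} give
\begin{equation}\label{eq:unknown}
\sum_j\big(1-H(S_j|E_\tau^j,V)\big)\le O(\tau N)+o(N).
\end{equation}

\medskip\noindent\textbf{Step 5: A class rarely meets a site twice.}
Write $i\sim j$ for distinct ports of one site. Conditioning on which port of the site is revealed gives
\[
H(B_i|E_\tau,V)=(1-r_i)H(B_i|E_\tau^i,V)-\sum_{j:\,j\sim i}r_jI(B_i;S_j|E_\tau^i,V).
\]
Sum over $i$. The left side becomes $u_V$, and by \eqref{eq:label} the first term on the right contributes at most $h'+o(N)$. The same identity for $H(S_i|E_\tau)$, summed with weights $\theta_i$, expresses $h'-g$. So \eqref{eq:equal} gives
\begin{equation}\label{eq:site}
\sum_{i\sim j}I(B_i;S_j|E_\tau^j,V)=o(N),\qquad\sum_{i\sim j}I(S_i;S_j|E_\tau^j)=o(N).
\end{equation}

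First consider ports $j$ with $i(j)\sim j$. Since $i(j)$ is then selected,
\[
\sum_{i:\,i\sim j}I(B_i;S_j|E_\tau^j,V)\ge\PP(i(j)\sim j)-\big(1-H(S_j|E_\tau^j,V)\big)-\hb\big(\PP(S_j\ne\sigma_jS_{i(j)})\big).
\]
By \eqref{eq:copy}, \eqref{eq:unknown} and \eqref{eq:site}, their expected number is at most $O(\tau N)+o(N)$.

Next consider pairs $j\sim j'$ with $i(j)=i(j')=i$ in another site. Call a site \emph{calm} if it is silent and, given $E_\tau$, each of its signs has mean of modulus at most $0.1$ and each pair of its signs takes every value with probability at most $0.3$. Let $\cO'$ be the set of ports in sites that are not calm. By \eqref{eq:unknown}, \eqref{eq:site} and Markov's inequality, $\E|\cO'|\le O(\tau N)+o(N)$.

The variable $(V,\cO',S_{\cO'})$ thus has entropy $O(\tau\log(1/\tau)N)+o(N)$. It determines $\sigma_jS_{i(j)}\one{i(j)\in\cO'}$ for every $j$. By \eqref{eq:copy}, and by \eqref{eq:pure} at time $\sqrt\tau$ for small $\tau$, the expected number of $j$ with $i(j)\in\cO'$ is at most $\delta(\tau)N+o(N)$, where $\delta(\tau)\to0$ as $\tau\to0$.

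It remains to count the pairs for which the sites of $j$ and $i$ are both calm. Fix $(S,V)$ and a value $T$ of $T_\tau$ for which this happens. Given $S_{T\cup\{i\}}$, the true value of $(S_j,S_{j'})$ has posterior probability at most $0.3/0.45=2/3$. Hence
\[
|S_j-\mu_j|+|S_{j'}-\mu_{j'}|\ge2/3\qquad\text{when }T_\tau=T\cup\{i\}.
\]
The map $T\mapsto T\cup\{i\}$ is injective on these sets, and $\PP(T_\tau=T\cup\{i\})\ge r_i\PP(T_\tau=T)$. By \eqref{eq:transfer} with $j^\circ=i(j)$, the expected number of such pairs is $o(N)$.

The classes do not depend on $\tau$. Letting $\tau\to0$, we conclude that in expectation only $o(N)$ ports share a site with another port of their class.

\medskip\noindent\textbf{Step 6: The classes form wires.}
Fix $\tau=\tau_0/2$. Let $M\to\infty$ so slowly that $M$ times the error sum in \eqref{eq:copy} is still $o(N)$. Cut each class, by a fixed rule, into \emph{pieces} of size $M$ and at most one smaller piece. The expected number of pieces is at most $dN+o(N)$. In expectation, only $o(N)$ ports lie in pieces on which $\sigma_jS_j$ is not constant.

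Let $\theta(c)$ be the total weight of a piece $c$. Suppose that $j$ is the only port of $c$ in its site. Given $V$, the probability that no other port of $c$ is revealed is at most $\prod_{j'\in c\setminus\{j\}}(1-r_{j'})$. If another port is revealed, it determines $S_j$ unless the piece is exceptional. Fano's inequality, \eqref{eq:deriv}, \eqref{eq:equal} and Step 5 give
\begin{equation}\label{eq:pieces}
dNe^{-\tau}-o(N)\le h_V'(\tau)\le\E\sum_c\theta(c)e^{-\tau\theta(c)}+o(N).
\end{equation}
For $x>0$ we have $xe^{-\tau(x-1)}\le x^{1-\tau}\le\tau+(1-\tau)x$, with equality only at $x=1$. The gap
\[
\Delta(x)=\tau+(1-\tau)x-xe^{-\tau(x-1)}
\]
is therefore at least a positive constant times $x$ on $\{1/q,2/q,\dots\}\setminus\{1\}$. Since $\sum_c\theta(c)=dN$, the bound on the number of pieces and \eqref{eq:pieces} give $\E\sum_c\Delta(\theta(c))=o(N)$.

So in expectation all but $o(N)$ ports lie in pieces of weight $1$ that meet no site twice. By \eqref{eq:weights}, these pieces are wires. They form a wiring determined by $V$.

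\medskip\noindent\textbf{Step 7: Few checks are exposed.}
Fix a check type. For each exposed check $F$ of this type, let $j\mapsto j^\circ$ be an assignment that exposes it, chosen as a function of $V$. By \eqref{eq:copy}, the estimate \eqref{eq:transfer} applies with $\sigma_j'=\sigma_j\sigma_{j^\circ}$. The ports $j^\circ$, $j\in F$, lie in distinct sites. They are therefore all revealed with probability at least $(\min_jr_j)^\kappa$, a positive constant.

A union bound under the posterior given $E_\tau^F$ shows that
\[
1\le\big|\E[\Pi_F|E_\tau^F]\big|+\sum_{j\in F}|S_j-\mu_j|.
\]
Multiply by the indicator that $F$ is exposed and all its assigned ports are revealed. Take expectations and sum over $F$. By \eqref{eq:parity} and \eqref{eq:transfer}, the expected number of exposed checks is $o(N)$.

Some value of $V$ thus gives a wiring of defect $o(1)$. By Lemma~\ref{lem:template}, the test is satisfiable.

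\subsection{Proof of Theorem~\ref{th:positive}}

The direct parts follow from Proposition~\ref{prop:direct}. Put $s_\lambda=s_\lambda(\cR(p))$. Constant $U$ gives $(\sa,0)\in\cR(p)$, so every single-letter law gives points
\begin{equation}\label{eq:corners}
(\scc,\sbb^+),\ \big(\sa,(\sbb+\scc-\sa)^+\big)\in\cR(p),
\end{equation}
where $x^+=\max\{x,0\}$. Hence $\lambda\scc+\sbb\le s_\lambda$ and $(\lambda-1)\sa+\sbb+\scc\le s_\lambda$.

For a code, let $U=M_2$, $Q_t=(Y_2^{t-1},Z_{t+1}^n)$, $U_t=(U,Q_t)$ and $U_t'=(U_t,Y_{1,t+1}^n)$. Given $X_t$, these are independent of the outputs at time $t$. By \eqref{eq:tele},
\begin{equation}\label{eq:sum}
\sbb_n+\scc_n=H(\mathbf Y_2)-H(\mathbf Z)+\sum_t\big[H(Y_{1,t},Z_t|U_t')-H(Y_{2,t}|U_t')\big].
\end{equation}

Let $\lambda\le1$, and evaluate single-letter quantities at time $t$ conditionally on the value of $Q_t$. By \eqref{eq:tele} and \eqref{eq:sum}, $\sbb_n=\sum_t\E\,\sbb(U_t)$ and $\sbb_n+\scc_n=\sum_t\E[\sbb(U_t')+\scc(U_t')]$. Since $\scc(U_t')\le\scc(U_t)$,
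\[
\lambda\scc_n+\sbb_n\le\sum_t\E\Big[(1-\lambda)\big(\sbb(U_t)+\lambda\scc(U_t)\big)+\lambda\big(\sbb(U_t')+\lambda\scc(U_t')\big)\Big]\le ns_\lambda.
\]
By \eqref{eq:fano}, $s_\lambda(\cC(p))\le s_\lambda$.

Let $\lambda\ge1$. We have $\sa_n\le\sum_tH(Y_{1,t}|Z_t)$, $H(\mathbf Y_2)\le\sum_tH(Y_{2,t})$ and $H(\mathbf Z)\ge\sum_tH(Z_t)-\mathsf D(P_{\mathbf Z}\|q_Z^n)$. Inserting these bounds in \eqref{eq:sum} gives
\[
(\lambda-1)\sa_n+\sbb_n+\scc_n\le ns_\lambda+\mathsf D(P_{\mathbf Z}\|q_Z^n).
\]
Thus $s_\lambda(\cC_{\mathsf{st}}(p))\le s_\lambda$ for all $\lambda\ge0$. Since $\cR(p)$ is compact, convex and closed under decreasing the rates, $\cC_{\mathsf{st}}(p)\subseteq\cR(p)$.

\subsection{Proof of Theorem~\ref{th:separation}}

Choose $0<\beta\le1/2$ and $0<\gamma\le1$ with $(\lambda-1)\gamma^2=4\beta^2$. Take the masked channel with one site $S=(u,v)$, a sign $W$, and $q=2$. Let $B=(uv,\mathrm{maj}(u,v,W))$, where $\mathrm{maj}$ is the majority. An independent flag, included in $A$, selects one of three cases. With probability $1/4$, $A$ contains a sign of mean $\beta u$ and $C=0$. With probability $1/4$, $C$ encodes a sign of mean $\gamma v$. Otherwise $C=0$. The input alphabet has $2\cdot4\cdot4\cdot2=64$ letters.

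Put
\[
J_n=\lambda H(\mathbf C|\mathbf A)+2n+H(\mathbf B)-I(\mathbf S;\mathbf A,\mathbf C).
\]
Lemma~\ref{lem:mask}(1) gives $s_\lambda(\cC(p))\ge J_n/n$ for every input law. Parts (2) and (3), with $O=(A,C)$, give
\[
(\lambda-1)\sa+\sbb+\scc\le\lambda H(C|A)+I(U;Y_2)-I(U;A,C)\le J_1,
\]
so $s_\lambda(\cR(p))\le\max J_1$.

Let $J^*$ be the value of $J_1$ under the uniform input. Let $\Delta_A$, $\Delta_B$ and $\Delta_C$ be the amounts by which $H(\mathbf A)$, $H(\mathbf B)$ and $H(\mathbf C|\mathbf A)$ fall below their values under the uniform input. Since $H(A,C|S)$ does not depend on the input law,
\[
J_n=nJ^*+\Delta_A-\Delta_B-(\lambda-1)\Delta_C.
\]

For $n=1$, let $x=\E u$ and $y=\E v$. The uniform input makes $B$ uniform, and $(u+v)/2$ is a function of $B$. Data processing therefore gives $\Delta_B\ge\iota((x+y)/2)$. By \eqref{eq:iota},
\[
\Delta_A=\tfrac14\iota(\beta x)\le\tfrac12\beta^2\big((x+y)^2+y^2\big)\le\iota\big(\tfrac{x+y}2\big)+\tfrac{\lambda-1}4\iota(\gamma y)\le\Delta_B+(\lambda-1)\Delta_C.
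\]
Hence $s_\lambda(\cR(p))\le J^*$.

For $n=9$, take the law whose density with respect to the uniform law is
\[
1+\frac12\Big(\prod_{t=1}^9u_t-\frac19\sum_{t=1}^9v_t\prod_{t'\ne t}u_{t'}\Big).
\]
Under the uniform law, $\E[u|B]=\E[v|B]$. So $\mathbf B$ remains uniform and $\Delta_B=0$. The perturbation is visible in $(\mathbf A,\mathbf C)$ only if all nine flags select the first case, or if eight select the first and one selects the second. Consequently
\[
4^9\Delta_A=\iota(\beta^9/2)\ge\frac{\beta^{18}}8,\qquad
4^9(\lambda-1)\Delta_C=9(\lambda-1)\,\iota(\beta^8\gamma/18)\le\frac{\beta^{18}}9.
\]
Thus $J_9>9J^*$, which proves the theorem.

\subsection{Proof of Theorem~\ref{th:main}}

By Propositions~\ref{prop:bclv} and~\ref{prop:reduction}, a Turing machine runs forever if and only if $(R_1^{(L)},R_2^{(L)})\notin\cC(p_L)$ for some $L\ge L_0$. The number $L_0$, the channels and the rates are computable from the machine and $L$. An enumeration as in (1) would therefore enumerate the machines that never halt, which is impossible.

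An algorithm as in (2), applied to $p^k$, would approximate $\cC(p)=\frac1k\cC(p^k)$ to within $c/k$. Since $\cC(p)$ is closed, every rational point outside it would be detected for some $k$. This contradicts (1).

Finally, $\cR(p)$ is obtained from the points \eqref{eq:corners} by decreasing coordinates and taking the convex hull. These points are computable, uniformly continuous functions of $p_{U,X}$, with $|\mathcal U|\le|\mathcal X|+1$. So $\frac1k\cR(p^k)$ can be computed to any accuracy, and (3) follows from (2) and Theorem~\ref{th:positive}.

\section{Concluding Remarks and Future Work}\label{sec:end}

The stealth condition in \cite{GP} can be weakened to a sublinear divergence, and it is unnecessary for the sum capacity. It cannot be removed. With it, the secrecy-capacity region of the SD-WTBC has a formula with one auxiliary random variable. Without it, the region is uncomputable.

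Theorem~\ref{th:main} concerns algorithms that must work for all channels, and the alphabets of $p_L$ grow with the test and with $L$. We have not shown that uncomputability persists for bounded alphabets, or that a single rational channel has an uncomputable region. We also do not know whether $s_\lambda(\cC(p))$ is computable for a fixed $\lambda>1$. Finally, it would be interesting to adapt the converse of Proposition~\ref{prop:reduction} to the two-receiver broadcast channel without an eavesdropper, now that Marton's region is known to be suboptimal \cite{HLL}.

\end{document}
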